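# The $L^p$-cohomology of symmetric spaces of noncompact type

Claude

*Autonomous unpublished manuscript*

**Abstract.** We compute the reduced $L^p$-cohomology of every symmetric space $G/K$ of noncompact type, in every degree and for all $p$ outside an explicit finite set. For $p>2$ its Harish-Chandra module is the local cohomology of the complex flag variety along an explicit union of $K_{\mathbb C}$-orbits. We also find the sharp range of low degrees in which unreduced $L^p$-cohomology vanishes for $p>2$, and the critical exponent in degree equal to the rank. For $SL_n(\mathbb R)$, $n\ge3$, this exponent is $n-1$.

## 1. Introduction

Let $X=G/K$ be a symmetric space of noncompact type, of dimension $D$ and rank $r$, with $G=\mathrm{Isom}(X)^0$. Let $1<p<\infty$, with conjugate exponent $p'$. We write $L^pH^k(X)$ for the cohomology of the complex of complex-valued forms $\omega$ with $\omega,d\omega\in L^p$. Its largest Hausdorff quotient is the reduced cohomology $L^p\bar H^k(X)$. The problem of computing these quasi-isometry invariants goes back to Gromov [G, §8] and Pansu.

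### Previous results

- Borel [Bo] treated $p=2$.
- Pansu treated degree one [P2] and real hyperbolic spaces [P1]. Bourdon and Rémy [BR2], building on work of Rumin and Pansu, treated complex hyperbolic spaces.
- Bader, Bader, Bader and Sauer [BBBS] recently proved Gromov's conjecture: $L^pH^k(X)=0$ for $k<r$, and $L^pH^r(X)$ is Hausdorff. Earlier cases are due to López Neumann [LN] and, for $p\le 2$, to Stern (see [BBBS]).
- Bourdon and Rémy proved that $L^pH^r(X)\neq0$ for large $p$ [BR1]. In [BR2] they raised the problem of determining the critical exponent in degree $r$, and found the value $2$ for $SL_3(\mathbb R)$.

To my knowledge, for $p\ne2$ no general computation was known in degrees $k\geq r$, and the answer was incomplete even for quaternionic hyperbolic spaces.

### New results

Let $\mathfrak g=\mathfrak k\oplus\mathfrak s$ be the Cartan decomposition, with involution $\theta$, and let $\mathfrak a\subset\mathfrak s$ be maximal abelian. Let $\Delta$ be the set of simple restricted roots and $(H_\alpha)_{\alpha\in\Delta}$ the dual basis of $\mathfrak a$. Let $\rho$ be the half-sum of the positive restricted roots, with multiplicities. Put
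$$Q_\alpha=2\rho(H_\alpha),\qquad E=\{Q_\alpha/m:\ \alpha\in\Delta,\ m\in\mathbb Z,\ 0<m<Q_\alpha\}.$$
The finite set $E$ is stable under $p\mapsto p'$.

The group $K_{\mathbb C}$ has finitely many orbits on the variety $\mathcal B$ of Borel subalgebras of $\mathfrak g_{\mathbb C}$. Each orbit $S$ has a point $\mathfrak b$ containing a $\theta$-stable Cartan subalgebra $\mathfrak t'\oplus\mathfrak a'$ of $\mathfrak g$, with $\mathfrak t'\subset\mathfrak k$ and $\mathfrak a'\subset\mathfrak a$. Restrict the half-sum $\delta_{\mathfrak b}$ of the roots of $\mathfrak b$ to $\mathfrak a'$, and extend it by zero on the orthogonal complement. Let $\nu_S\in\mathfrak a^*$ be the dominant conjugate of the result. Define
$$p(S)=\max_{\alpha\in\Delta}\frac{Q_\alpha}{(\rho-\nu_S)(H_\alpha)}\in[2,\infty],\qquad Z_p=\bigcup_{p(S)<p}S,\qquad p_k=\min_{\operatorname{codim}S\le k}p(S).$$
The orbits with $p(S)=2$ are the closed ones. They have codimension $q_0=\frac12(D-\operatorname{rk}\mathfrak g_{\mathbb C}+\operatorname{rk}\mathfrak k_{\mathbb C})$. A subscript $K$ denotes $K$-finite vectors.

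**Theorem A.** *Let $p>2$ and $p\notin E$. Then $Z_p$ is Zariski closed, $L^p\bar H^k(X)$ is an admissible representation of $G$ of finite length, and for every $k$*
$$L^p\bar H^k(X)_K\;\cong\;H^k_{Z_p}(\mathcal B,\mathcal O_{\mathcal B})$$
*as $(\mathfrak g,K)$-modules. In particular, $L^p\bar H^k(X)$ vanishes unless $\operatorname{codim}Z_p\le k\le q_0$. It is nonzero whenever $Z_p$ has an irreducible component of codimension $k$.*

This also settles $p<2$, $p\notin E$, because $L^p\bar H^k(X)$ is dual to $L^{p'}\bar H^{D-k}(X)$ [P1, Cor. 14]. The next two theorems concern unreduced cohomology and have no exceptional set.

**Theorem B.** *Let $k\ge1$ and $\max(p,p')<p_{k-1}$. Then $L^pH^j(X)=0$ for all $j<k$, and $L^pH^k(X)$ is Hausdorff. If moreover $p>2$, then $L^pH^k(X)\ne0$ if and only if $p>p_k$.*

**Theorem C.** *We have $p_{r-1}=\infty$ and $\min_\alpha Q_\alpha\le p_r\le\max(2,\max_\alpha Q_\alpha)$. Unless $X$ is a product of hyperbolic planes,*
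$$L^pH^r(X)\neq0\iff p>p_r .$$
*In particular, the critical exponent takes the following values.*

| group | range | $p_r$ |
|---|---|---|
| $SL_n(\mathbb R)$ | $n\ge3$ | $n-1$ |
| $SL_n(\mathbb C)$ | $n\ge2$ | $2n-2$ |
| $Sp_{2n}(\mathbb R)$ | $n\ge3$ | $2n$ |
| $SO(a,b)$ | $2\le a<b$, or $a=b\ge4$ | $a+b-2$ |
| $SU(a,b)$ | $1\le a<b$, or $a=b\ge4$ | $2(a+b-1)$ |
| $SL_n(\mathbb H)$, $Sp(a,b)$ | $n\ge 2$; $a,b\ge1$ | $\max_\alpha Q_\alpha$ |

The case $k=r$ of the first part of Theorem B recovers Gromov's conjecture, proved in [BBBS]. For fixed $p$ the vanishing range is in general longer, and it grows to $j<q_0$ as $p\to2$.

**Theorem D.** *Let $X$ have rank one and let $p>2$. Suppose that $x=Q_\alpha/p$ is not an integer.*

*(i) For quaternionic hyperbolic $n$-space, $n\ge2$, we have $Q_\alpha=4n+2$, and $L^p\bar H^k\neq0$ exactly when*
$$k-1<x<k\ \text{ and }\ 1\le k\le 2n-2,\qquad\text{or}\qquad k<x<k+1\ \text{ and }\ n\le k\le 2n.$$

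*(ii) For the Cayley hyperbolic plane we have $Q_\alpha=22$, and $L^p\bar H^k\ne0$ exactly in the following cases.*

| $k$ | 1 | 2 | 3 | 4 | 5 | 6 | 7 | 8 |
|---|---|---|---|---|---|---|---|---|
| $x\in$ | (0,1) | (1,2) | (2,4) | (4,6) | (5,7) | (7,9) | (9,10) | (10,11) |

Outside the range of Theorem B and its Poincaré dual, we do not decide whether $L^pH^k(X)$ is Hausdorff, and we do not treat $p\in E$.

### Method

Our construction resembles that of Čap, Harrach and Julg [CHJ]. They map the BGG complex of the boundary sphere of complex hyperbolic space into the interior de Rham complex, and cut it off where the resulting forms become square integrable. The cohomology created by the cut is dense in the space of $L^2$-harmonic forms.

We cut at the weight $Q_\alpha/p$ instead, and we do so on all the flag manifolds $G/P$ at once. Since we only need cohomology classes, smooth extension to a compactification can replace their harmonic Poisson extension. We then identify the cut-off complex by a universal property.

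Similar weight truncations occur for arithmetic quotients in [GHM] and [F]. The local homotopies in §3 are of the kind used in [P1].

## 2. Preliminaries

For $I\subset\Delta$ let $P_I=M_IA_IN_I$ be the standard parabolic subgroup with $\mathfrak a_I=\mathrm{span}\{H_\alpha:\alpha\in I\}$. Thus $P_\emptyset=G$ and $P_\Delta$ is minimal. Put $K_I=K\cap M_I$ and $\mathfrak n=\mathfrak n_\Delta$. Induction is **unnormalized** throughout.

Let $\mathcal C_p$ be the class of finite length $(\mathfrak g,K)$-modules whose $K$-finite matrix coefficients lie in $L^p(G)$. It is closed under finite sums and subquotients. We use four standard facts.

**(F1) Asymptotics** [CM, §§7–8]. For $V$ of finite length, the following are equivalent:

- $V\in\mathcal C_p$;
- every $K$-finite matrix coefficient is $o(e^{-2\rho(H)/p})$ at $\exp H$, as $H\to\infty$ in the closed positive chamber;
- every generalized $\mathfrak a$-weight $\mu$ of $V/\mathfrak nV$ satisfies $\operatorname{Re}\mu(H_\alpha)>Q_\alpha/p$ for all $\alpha$.

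In that case the same inequality holds, for $\alpha\in I$, for every generalized $\mathfrak a_I$-weight of every $H_j(\mathfrak n_I,V)$. For $I=\Delta$ this follows from [HS, Prop. 2.32], by which each weight of $H_j$ dominates a weight of $H_0$. For general $I$, take the least $j$ in which a given weight occurs. The weight space is a Harish-Chandra module for $M_IA_I$. By Casselman's theorem it has nonzero $(\mathfrak n\cap\mathfrak m_I)$-coinvariants, and these survive in the Hochschild–Serre spectral sequence for $H_*(\mathfrak n,V)$.

**(F2) The Cousin complex** [BB, Ke]. The orbits $S$ are smooth and affinely embedded in $\mathcal B$, and $\Gamma(\mathcal B,-)$ is exact and faithful on $\mathcal D_{\mathcal B}$-modules. Put $\mathcal I(S)=H_S^{\operatorname{codim}S}(\mathcal B,\mathcal O)$. For a closed union of orbits $Z$, the modules $H_Z^k(\mathcal B,\mathcal O)$ are therefore the cohomology of a complex of $(\mathfrak g,K)$-modules
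$$C_Z^k=\bigoplus_{S\subset Z,\ \operatorname{codim}S=k}\mathcal I(S).$$
It is a subcomplex of $C_{\mathcal B}$, which is Zuckerman's resolution of the trivial module $\mathbb C$ (see [J]).

Moreover, $H^k_Z(\mathcal B,\mathcal O)\neq0$ if and only if the sheaf $\mathcal H_Z^k(\mathcal O)$ is nonzero. This holds if $Z$ has a component of codimension $k$. If $Z$ is smooth of pure codimension $k$, no other degree occurs.

**(F3) Standard modules** [V, §2], [HMSW]. The module $\mathcal I(S)$ is a Langlands standard module:
$$\mathcal I(S)\cong\mathrm{Ind}_{P_I}^G(\sigma\otimes e^{\rho-\nu_S})_K,\qquad I=\{\alpha\in\Delta:\langle\nu_S,\alpha\rangle>0\},$$
where $\sigma$ is a tempered representation of $M_I$. For dominant $H$, its matrix coefficients at $\exp(-H)$ are bounded by a polynomial in $|H|$ times $e^{(\nu_S-\rho)(H)}$ [Kn, Props. 7.14–7.15].

**(F4) Convolution.** By the Kunze–Stein phenomenon [Co] and interpolation, convolution with a function in $L^q(G)$, $1<q<2$, is bounded on $L^s(G)$ for $q<s<q'$.

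If $p>2$ and $f_1\in L^p(X)$, $f_2\in L^{p'}(X)$ are $K$-invariant, then for dominant $H$
$$|\langle \exp(H) f_1,f_2\rangle|\le\varphi_{(1-2/p)\rho}(\exp H)\,\|f_1\|_p\|f_2\|_{p'}\le Ce^{-2\rho(H)/p}\|f_1\|_p\|f_2\|_{p'}.\tag{1}$$
Here $\varphi_\nu$ is the spherical function. The first inequality is Herz's majorization principle [He]. The second follows from the convergence of the $c$-function integral at the strictly dominant parameter $(1-2/p)\rho$.

**Lemma 1.** *If $S'\subset\bar S$, then $\nu_{S'}(H_\alpha)\le\nu_S(H_\alpha)\le\rho(H_\alpha)$ for all $\alpha$. Hence $Z_p$ is closed.*

*Proof.* Fix a Cartan subalgebra $\mathfrak h\supset\mathfrak a$ with a compatible positive system, half-sum $\delta$ and Weyl group $W_{\mathbb C}$. Let $w_S\in W_{\mathbb C}$ be the relative position of $\mathfrak b$ and $\theta\mathfrak b$ for $\mathfrak b\in S$. Then $2\nu_S$ is conjugate to $\delta_{\mathfrak b}-\theta\delta_{\mathfrak b}$, hence to $\delta-w_S\delta$. Also $w_{S'}\le w_S$ in the Bruhat order.

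Suppose $w<s_\gamma w$ for a positive root $\gamma$. Then $\langle\delta,\gamma\rangle$ and $\langle w\delta,\gamma\rangle$ are both positive. So $\delta-w\delta$ lies on the segment from $\delta-s_\gamma w\delta$ to its image under $s_\gamma$. By induction, $\nu_{S'}$ lies in the convex hull of $W_{\mathbb C}\nu_S$.

Since $\nu_S$ and $H_\alpha$ are dominant, the first inequality follows. The second follows because the open orbit has $\nu=\rho$. ∎

Write $U\perp\mathcal C_p$ if $\mathrm{Ext}^j_{\mathfrak g,K}(V,U)=0$ for all $j\ge0$ and all $V\in\mathcal C_p$.

**Lemma 2.** *Let $p>2$.*

*(a) Let $\sigma$ be a Harish-Chandra module of $M_IA_I$ on which some $H_\alpha$, $\alpha\in I$, acts by a real scalar $\le Q_\alpha/p$. Then $\mathrm{Ind}_{P_I}^G(\sigma)_K\perp\mathcal C_p$.*

*(b) If $p(S)<p$, then $\mathcal I(S)\in\mathcal C_p$. If $p(S)\ge p$, then $\mathcal I(S)\perp\mathcal C_p$.*

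*Proof.* (a) Shapiro's lemma and Hochschild–Serre give a spectral sequence
$$\mathrm{Ext}^a_{\mathfrak m_I+\mathfrak a_I,K_I}(H_b(\mathfrak n_I,V),\sigma)\Rightarrow\mathrm{Ext}^{a+b}_{\mathfrak g,K}(V,\mathrm{Ind}_{P_I}^G(\sigma)_K).$$
By (F1), the central element $H_\alpha$ has disjoint spectra on the two arguments on the left. So all these groups vanish.

(b) The first claim follows by integrating the bound in (F3) in polar coordinates.

For the second, take $I$ as in (F3) and write $y=(1-2/p)\rho-\nu_S=\sum y_\alpha\alpha$. The hypothesis says that some $y_\alpha\le0$. By (a), it suffices to find such an $\alpha$ in $I$.

Suppose instead that $y_\alpha>0$ for all $\alpha\in I$, and put $y'=\sum_{\beta\notin I}y_\beta\beta$. For $\beta\notin I$,
$$\langle y',\beta\rangle\ge\langle y,\beta\rangle=(1-2/p)\langle\rho,\beta\rangle>0 .$$
Thus $y'$ is strictly dominant for the root system spanned by $\Delta\setminus I$, so all its coefficients are positive. This contradicts the hypothesis. ∎

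## 3. The cut-off boundary complex

In this section $1<p<\infty$ and $p\notin E$.

The cotangent bundle of $G/P_I$ is $G\times_{P_I}\mathfrak n_I$. Decompose $\Lambda^j\mathfrak n_I=\bigoplus_\mu\Lambda^j_\mu$ into $\mathfrak a_I$-weight spaces. For $\alpha\in I$ put
$$c_\alpha(\mu)=\mu(H_\alpha)-Q_\alpha/p .$$
This number is nonzero because $p\notin E$. The weight spaces with $c_\alpha>0$ span a $P_I$-stable subspace, which defines an ideal $F_\alpha\subset\Omega(G/P_I)$. It is stable under $d$, by Step 2 below applied with $Y$ a point. Define
$$T_p=\bigoplus_{I\subset\Delta}\Big(\Omega(G/P_I)\Big/\sum_{\alpha\in I}F_\alpha\Big)[-|I|].$$
This is the total complex formed from $d$ and the alternating sum of the pull-backs along $G/P_{I\cup\{\alpha\}}\to G/P_I$. The summand for $I=\emptyset$ is $\mathbb C$, in degree $0$.

For $SU(n+1,1)$ and $p$ slightly larger than $2$, the top cohomology of $T_p$ is exactly the quotient $\Gamma(\mathcal H_n)/\operatorname{im}D_n$ of the BGG complex studied in [CHJ].

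We use Oshima's compactification [O]. The closure $\bar X$ of $X$ in it is a compact manifold with corners, with a smooth $G$-action and orbits $O_I=G/K_IA_IN_I$. For $t\in[0,\infty)^\Delta$ with zero set $I$, put
$$a(t)=\exp\Big(-\sum_{\alpha\notin I}(\log t_\alpha)H_\alpha\Big),\qquad [g,t]=g\,a(t)K_IA_IN_I\in O_I.$$
The maps $(\bar n,t)\mapsto[g\bar n,t]$ on $\theta(N_\Delta)\times[0,\infty)^\Delta$ are charts. The closed face $\bar O_I$ fibres over $G/P_I$ by $[g,t]\mapsto gP_I$. The fibre is a manifold with corners with interior $M_I/K_I$, so it is contractible.

We compare $T_p$ with three other complexes:

- $\mathcal L_p$ is the $L^p$ de Rham complex of $X$.
- $\mathcal A_p=\Omega(\bar X)\cap\mathcal L_p$.
- $T_p'$ is defined like $T_p$, with $G/P_I$ replaced by $\bar O_I$. Here $F_\alpha$ is replaced by the ideal generated by its pull-back, and the maps between summands are restrictions to faces. The summand for $I=\emptyset$ is $\Omega(\bar X)$.

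**Proposition 3.** *Inclusion and pull-back give $G$-equivariant chain maps*
$$\mathcal L_p\longleftarrow\mathcal A_p\longrightarrow T_p'\longleftarrow T_p$$
*that are quasi-isomorphisms on each $K$-isotypic component. Consequently*
$$L^p\bar H^k(X)_K\cong H^k((\mathcal A_p)_K)\cong H^k((T_p)_K)$$
*as $(\mathfrak g,K)$-modules, and these modules have finite length. The space $\mathcal A_p$ is locally constant in $p\notin E$.*

*Proof.* **Step 1: collars.** Let $U\subset M_I/K_I$ be open, relatively compact and $K_I$-invariant. Put $Y=U\times[0,\varepsilon)^I$ and consider
$$K\times_{K_I}Y\to\bar X,\qquad(k,mK_I,t)\mapsto[km,(t,1)],$$
where the coordinates outside $I$ are set equal to $1$. At $t=0$ this is the inclusion of an open subset of $O_I=K\times_{K_I}(M_I/K_I)$. The charts show that it is a local diffeomorphism there. So for small $\varepsilon$ it is a diffeomorphism onto an open set. Such collars form a basis of the invariant neighbourhoods of any $K$-orbit in $O_I$.

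Use the canonical connection on $K\to K/K_I$. A horizontal vector of weight $\lambda$ is given by $\xi+\theta\xi$ with $\xi\in\mathfrak g_{-\lambda}$, where $\lambda$ is an $\mathfrak a_I$-weight of $\mathfrak n_I$. Write $t^\lambda=\prod_{\alpha\in I} t_\alpha^{\lambda(H_\alpha)}$. After translation from $kma(t,1)K$ to the origin, this vector becomes the $\mathfrak s$-component of
$$t^{-\lambda}\mathrm{Ad}(m^{-1})\xi+t^{\lambda}\mathrm{Ad}(m^{-1})\theta\xi .$$
For small $\varepsilon$ its length is uniformly comparable to $t^{-\lambda}|\xi|$. Vectors of different weights are orthogonal to each other and to the $Y$-directions.

On the interior of $Y$ the induced metric is comparable to the cylindrical metric $g_U+\sum(dt_\alpha/t_\alpha)^2$. Hence horizontal forms of weight $\mu$ have size $t^\mu$, and the volume form is comparable to $t^{-2\rho}$ times the cylindrical one. Therefore:

$(*)$ A form is $L^p$ on the collar if and only if each component $\beta$ of weight $\mu$ satisfies $\big(\prod_{\alpha\in I} t_\alpha^{c_\alpha(\mu)}\big)\beta\in L^p$ for the cylindrical metric.

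For a form smooth on $\bar X$, condition $(*)$ says that finitely many normal derivatives of its coefficients vanish along each boundary hypersurface. These conditions depend only on the integers $\lfloor Q_\alpha/p\rfloor$. So $\mathcal A_p$ is locally constant in $p$, and it is closed in $\Omega(\bar X)$. It is thus a smooth Fréchet representation of $G$. Its inclusion in $\mathcal L_p$ is continuous by the closed graph theorem.

For a form in $\mathcal A_p$, a component with $c_\alpha<0$ restricts to zero on $\{t_\alpha=0\}$. So $\mathcal A_p\to T'_p$ is a chain map. The metric estimate also shows that all smooth forms on $\bar X$ are bounded on $X$.

**Step 2: a filtration.** Fix a $K$-type $\tau$. For any $K_I$-manifold $Y$,
$$\Omega(K\times_{K_I}Y)_\tau=\bigoplus_{j,\mu}\big(C^\infty(K)_\tau\otimes\Lambda^j_\mu\otimes\Omega(Y)\big)^{K_I}.\tag{2}$$
Here $d=\pm d_Y+d'$, where $d'$ is a sum of three terms:

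- horizontal differentiation, acting on the finite-dimensional space $C^\infty(K)_\tau$;
- the Lie bracket term, acting on $\Lambda\mathfrak n_I$;
- the curvature term, which contracts with the vector fields of $\mathfrak k_I$ on $Y$.

So $d'$ has order zero on $Y$ and raises $j$. It lowers none of the numbers $\mu(H_\alpha)$. This is clear for the first and third terms. For the second it follows from $[\mathfrak k_\lambda,\mathfrak k_{\lambda'}]\subset\mathfrak k_{\lambda+\lambda'}+\mathfrak k_{\lambda-\lambda'}$, where $\mathfrak k_\lambda=\mathfrak k\cap(\mathfrak g_\lambda+\mathfrak g_{-\lambda})$. In particular $d'$ preserves condition $(*)$.

Regard $\mathcal L_p$, $\mathcal A_p$ and $T'_p$ as sheaves on $\bar X$, with integrability required locally on $\bar X$. Filter their $\tau$-isotypic sections over a collar by $j$. The graded complexes have the form (2), with $\Omega(Y)$ replaced respectively by:

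- $\mathcal L_\mu$, the forms $\beta$ such that $\beta$ and $d_Y\beta$ satisfy $(*)$ locally on $Y$;
- $\mathcal A_\mu=\Omega(Y)\cap\mathcal L_\mu$;
- $T'_\mu=\bigoplus_{J\subset I^-}\Omega(Y\cap\{t_\alpha=0,\ \alpha\in J\})[-|J|]$, where $I^-=\{\alpha\in I:c_\alpha(\mu)<0\}$.

**Step 3: the graded pieces.** Suppose first that $c_\alpha<0$ for some $\alpha$. Let $\Phi_u$ be the flow $t_\alpha\mapsto e^{-u}t_\alpha$, with generator $\zeta$. On each box $U'\times(0,\varepsilon']^I$ with $U'\subset U$ compact, $\Phi_u^*$ has norm at most $e^{c_\alpha u}$ for the weighted norm in $(*)$.

Hence $-\int_0^\infty\Phi_u^*\iota_\zeta\,du$ converges. By Cartan's formula it is a contracting homotopy of $\mathcal L_\mu$. It equals $\int_0^{t_\alpha}\iota_{\partial/\partial t_\alpha}$, so it preserves smoothness and also contracts $\mathcal A_\mu$. The complex $T'_\mu$ is acyclic too, because $I^-\ne\emptyset$ and all restrictions between faces of $Y$ are quasi-isomorphisms.

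Now suppose that all $c_\alpha>0$. Then $\mathcal A_\mu=T'_\mu=\Omega(Y)$, with cohomology $H^*(U)$. Put $s=-\log t_\alpha$ and choose a compactly supported smooth function $\chi(s)$ of integral one. The operator
$$\beta\mapsto\int\chi(s_0)\Big(\int_{s_0}^s\iota_{\partial_s}\beta\Big)ds_0$$
is bounded for the weighted norms by Young's inequality, since $c_\alpha>0$. It is a homotopy from the identity to the projection onto forms pulled back from the remaining variables, given by averaging against $\chi$.

Repeat this for each $\alpha\in I$. Then $\mathcal L_\mu$ is homotopy equivalent to the locally $L^p$ de Rham complex of $U$, whose cohomology is $H^*(U)$.

In both cases $\mathcal L_\mu\leftarrow\mathcal A_\mu\to T'_\mu$ are quasi-isomorphisms. Taking $K_I$-invariants is exact, and the filtration is finite. So $\mathcal L_p\leftarrow\mathcal A_p\to T_p'$ are quasi-isomorphisms on $\tau$-isotypic sections over every collar.

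**Step 4: globalization.** The $\tau$-isotypic sections define sheaves on the compact space $K\backslash\bar X$. They are modules over $C^\infty(\bar X)^K$, since such functions have bounded differential on $X$. So they are fine, and the stalkwise quasi-isomorphisms of Step 3 are global quasi-isomorphisms.

For $T_p\to T'_p$, apply (2) with $Y$ the fibre of $\bar O_I\to G/P_I$. Since $Y$ is contractible, pull-back is a quasi-isomorphism on each graded piece of each summand.

The $K$-finite terms of $T_p$ have finite filtrations by representations induced from finite-dimensional modules. So they are admissible of finite length. Thus the Banach complex $(\mathcal L_p)_\tau$ has finite-dimensional cohomology, and its differential has closed range. The projection onto the $\tau$-component is a bounded chain map, so $L^p\bar H^k(X)_\tau=H^k((\mathcal L_p)_\tau)$. All the maps are continuous and $G$-equivariant, so the resulting isomorphisms commute with $\mathfrak g$. ∎

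## 4. Proof of Theorem A

Let $p>2$, $p\notin E$, and write $T=(T_p)_K$.

*The cohomology of $T$ lies in $\mathcal C_p$.* By Proposition 3, a $K$-finite class in $L^p\bar H^k(X)$ has a representative $\omega\in\mathcal A_p$. Since $\mathcal A_p$ is locally constant in $p$, we have $\omega\in L^s$ for some $s\in(2,p)$. By admissibility, a $K$-finite linear functional is continuous. By Hahn–Banach it is given by a form $\eta\in L^{p'}$.

The matrix coefficient $g\mapsto\int g\omega\wedge\eta$ is bounded. It is dominated by the convolution of an $L^{p'}$ function with an $L^s$ function. Since $p'<s<p$, it lies in $L^s(G)$ by (F4), and hence in $L^p(G)$.

*Two triangles.* The projection $T\to\mathbb C$ onto the summand $I=\emptyset$ is a chain map. Its kernel has a finite filtration by shifts of modules $\mathrm{Ind}_{P_I}^G(\Lambda^j_\mu)_K$, with $I\ne\emptyset$ and $\mu(H_\alpha)<Q_\alpha/p$ for $\alpha\in I$. These are $\perp\mathcal C_p$ by Lemma 2(a).

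By Lemma 1 and (F2) we also have a morphism $C_{Z_p}\to C_{\mathcal B}\simeq\mathbb C$. By Lemma 2(b), the terms of $C_{Z_p}$ lie in $\mathcal C_p$, and those of $C_{\mathcal B}/C_{Z_p}$ are $\perp\mathcal C_p$.

Work in the bounded derived category of $(\mathfrak g,K)$-modules. Let $V$ be any object whose cohomology modules lie in $\mathcal C_p$. There are no nonzero morphisms from $V$ to any shift of the cone of $T\to\mathbb C$, or of the cone of $C_{Z_p}\to\mathbb C$. Hence
$$\mathrm{Hom}(V,T)\cong\mathrm{Hom}(V,\mathbb C)\cong\mathrm{Hom}(V,C_{Z_p}),$$
naturally in $V$. Both $T$ and $C_{Z_p}$ are such objects $V$. By Yoneda's lemma they are isomorphic.

Taking cohomology proves the isomorphism in Theorem A. The remaining statements follow from (F2) and the density of $K$-finite vectors. ∎

## 5. Proof of Theorem B

Choose $u\notin E$ with $\max(p,p')<u<p_{k-1}$. Then $\operatorname{codim}Z_u\ge k$, so $L^u\bar H^j(X)=0$ for $j<k$.

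Regard $\mathcal N_j=(\mathcal A_{u'}^{D-j})_K$ as a space of $j$-dimensional currents, with boundary operator $\partial$. Poincaré duality and Proposition 3 give
$$H_j(\mathcal N)=0\qquad(j<k).\tag{3}$$
We turn this into a bounded homotopy.

**Smoothing.** Let $\mathcal G$ be a $G$-invariant parametrix of the Hodge Laplacian $\Box$, with kernel supported near the diagonal. For example, cut off the kernel of $\int_0^1e^{-t\Box}dt$ by a function of the distance. Put
$$B=d^*\mathcal G,\qquad R=1-dB-Bd.$$
The operator $B$ has an integrable convolution kernel, so it is bounded on every $L^s$. The operator $R$ commutes with $d$ and has a smooth compactly supported convolution kernel. So $R$ maps $L^s$ to $L^s\cap L^\infty$.

**Kernels.** The $j$-dimensional currents supported at the origin of $X$ form the projective $(\mathfrak g,K)$-module
$$\mathcal P_j=U(\mathfrak g)\otimes_{U(\mathfrak k)}\Lambda^j(\mathfrak g/\mathfrak k).$$
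A $(\mathfrak g,K)$-map $f:\mathcal P_i\to\mathcal N_j$ defines an operator from $j$-forms to $i$-forms by
$$(f^*\omega)(g\xi)=\langle g f(\xi),\omega\rangle,\qquad g\in G,\ \xi\in\Lambda^i(\mathfrak g/\mathfrak k).$$
Since $f(\xi)\in L^{u'}$, (F4) shows that $f^*$ is bounded on $L^s$ for $u'<s<u$.

Each $f(\xi)$ is a smooth vector in $L^{s'}$. Differentiating in $g$ gives $\langle v,f^*\omega\rangle=\langle f(v),\omega\rangle$ for all $v\in\mathcal P_i$. Therefore $(f\partial)^*=df^*$. Stokes' formula on the complete manifold $X$ gives $(\partial f)^*=f^*d$ on $\mathcal L_s$.

**The homotopy.** The transpose of $R$ is a chain map $\phi:\mathcal P\to\mathcal N$ with $\phi^*=R$. By (3) and projectivity, there are $(\mathfrak g,K)$-maps $\kappa_j:\mathcal P_j\to\mathcal N_{j+1}$ for $j<k$ with
$$\phi_j=\partial\kappa_j+\kappa_{j-1}\partial.$$
On forms of degree at most $k$, put $h=B+\kappa^*$. This single operator is bounded on $L^s$ for all $s\in(u',u)$, and
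$$dh+hd=1\quad\text{in degrees }<k.$$
Hence $L^sH^j(X)=0$ for $j<k$.

It also follows that a $k$-form $\omega\in L^s$ is exact in $\mathcal L_s$ if and only if $\omega=dh\omega$. This is a closed condition, so $L^sH^k(X)$ is Hausdorff. The condition does not depend on $s$. Letting $u\to p_{k-1}$, we see that $R$ induces continuous equivariant injections
$$L^sH^k(X)\hookrightarrow L^{s_1}H^k(X)\qquad\text{for }\ p_{k-1}'<s<s_1<p_{k-1}.\tag{4}$$

**Non-vanishing.** Suppose $p>p_k$. Choose $s\in(p_k,p)\setminus E$. Then $Z_s$ has codimension exactly $k$, so $L^sH^k(X)\ne0$ by Theorem A. Now (4) gives $L^pH^k(X)\neq0$.

**Vanishing.** Suppose $2<p\le p_k$, and put $V=L^pH^k(X)_K$. Choose $s\in(p,p_{k-1})\setminus E$. Since $\operatorname{codim}Z_s\ge k$, (4) and Theorem A give
$$V\hookrightarrow H^k_{Z_s}(\mathcal B,\mathcal O)\hookrightarrow\bigoplus_{\operatorname{codim}S=k}\mathcal I(S).$$
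All these orbits have $p(S)\ge p$. By Lemma 2(b), it suffices to show that $V\in\mathcal C_p$.

A matrix coefficient of $V$ has the form $\int g\omega\wedge\eta$, with $\omega\in L^p$ and $\eta\in L^{p'}$ both $K$-finite. The function $|\omega|$ is dominated by a $K$-invariant $L^p$ function. Indeed, take a multiple of $(\sum|\omega_i|^2)^{1/2}$, where $(\omega_i)$ is a basis of the $K$-span of $\omega$, orthonormal for an invariant inner product. The same applies to $\eta$.

Apply (1), and approximate both dominating functions by compactly supported $K$-invariant functions. This shows that the coefficient is $o(e^{-2\rho(H)/p})$. By (F1), $V\in\mathcal C_p$, so $V=0$. Since $L^pH^k(X)$ is Hausdorff, it vanishes. ∎

## 6. Proof of Theorem C

**Lower bounds.** Let $S$ have codimension $k$. By [RS] there are simple roots $\beta_1,\dots,\beta_k$ of $\mathfrak g_{\mathbb C}$ and orbits $S=S_0,S_1,\dots,S_k$ with the following properties. The orbit $S_k$ is open, and $S_i$ is dense in the saturation of $S_{i-1}$ by the $\mathbb P^1$-fibration of type $\beta_i$.

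Suppose that no $\beta_i$ restricts to $\alpha\in\Delta$. Then all the $S_i$ have the same image in $G_{\mathbb C}/(P_{\{\alpha\}})_{\mathbb C}$. The open orbit contains a Borel subalgebra of $(\mathfrak p_{\Delta})_{\mathbb C}$, so $S$ contains a Borel subalgebra $\mathfrak b\subset(\mathfrak p_{\{\alpha\}})_{\mathbb C}$. We may choose its Cartan subalgebra $\mathfrak t'\oplus\mathfrak a'$ in the Levi factor. Then
$$H_\alpha\in\mathfrak a',\qquad\delta_{\mathfrak b}(H_\alpha)=\rho(H_\alpha).\tag{5}$$
Passing to the dominant conjugate cannot decrease the value on $H_\alpha$, so $p(S)=\infty$. Such an $\alpha$ exists whenever $k<r$. Hence $p_{r-1}=\infty$.

Now let $k=r$ and $p(S)<\infty$. Then each element of $\Delta$ is the restriction of exactly one $\beta_i$. Let $\alpha$ be the restriction of $\beta_1$. By the previous paragraph, $S_1$ contains some $\mathfrak b$ satisfying (5).

A point of $S$ is obtained from $\mathfrak b$ either by reflection in the complex root $\beta_1$, or by a Cayley transform through the real root $\beta_1$ [RS]. This changes the restricted half-sum by $-\beta_1|_{\mathfrak a'}$ or by $-\beta_1/2$, respectively. Since $\beta_1(H_\alpha)=1$, we get
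$$\nu_S(H_\alpha)\ge\rho(H_\alpha)-1,\qquad\text{so}\qquad p(S)\ge Q_\alpha.\tag{6}$$
Thus $p_r\ge\min Q_\alpha$.

**Upper bound.** If $p>\max(2,\max Q_\alpha)$, then only $0$-forms survive in $T_p$. So $T_p$ lies in degrees $\le r$. Theorem A gives $\operatorname{codim}Z_p\le r$, and hence $p_r<p$.

**The equivalence.** For $p>2$ this is Theorem B. If $p_r>2$, vanishing for $p\le2$ follows from (4).

If $p_r=2$, then $q_0=r$. Since $X$ is not a product of hyperbolic planes, $D>2r$, so $D-r>q_0$. Theorem A and duality give $L^p\bar H^r(X)=0$ for $p<2$, $p\notin E$. By (4) the same holds for all $p<2$. It holds for $p=2$ because reduced $L^2$-cohomology vanishes outside degree $D/2$ [Bo]. Finally, $L^pH^r(X)$ is Hausdorff for every $p$.

**The table.** For $SL_n(\mathbb H)$ and $Sp(a,b)$, the simple roots with nonzero restriction are pairwise orthogonal, as the Satake diagrams show. The corresponding saturations commute, so any $\beta_i$ can be placed first. Then (6) holds for every $\alpha$, and $p_r=\max Q_\alpha$.

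For the other rows we exhibit an orbit of codimension $r$ with $p(S)=\min Q_\alpha$. Let $\mathfrak q$ be a $\theta$-stable parabolic subalgebra of $\mathfrak g_{\mathbb C}$, with real Levi subgroup $L$. The set
$$Y_{\mathfrak q}=K_{\mathbb C}\cdot\{\mathfrak b:\mathfrak b\subset\mathfrak q\}$$
is a bundle over the closed orbit $K_{\mathbb C}\cdot\mathfrak q$, with fibre the flag variety of $L$. It is smooth and closed, of codimension $\frac12(D-\dim L/(L\cap K))$. For its dense orbit $S$, the parameter $\nu_S$ is the dominant conjugate of the half-sum of the positive restricted roots of $L$.

The following choices give codimension $r$. We use the usual coordinates and numbering of the simple restricted roots.

| $G$ | $L$ | $Q_i$ | $\rho-\nu_S$ |
|---|---|---|---|
| $SL_n(\mathbb R)$ | $S(GL_1(\mathbb C)\times GL_{n-2}(\mathbb R))$ | $i(n-i)$ | $(1,\dots,1,-1,\dots,-1)$ |
| $SL_n(\mathbb C)$ | $GL_{n-1}(\mathbb C)$ | $2i(n-i)$ | $(1,\dots,1,-1,\dots,-1)$ |
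| $Sp_{2n}(\mathbb R)$ | $U(1)\times Sp_{2n-2}(\mathbb R)$ | $i(2n+1-i)$ | $(1,\dots,1)$ |
| $SO(a,b)$ | $SO(2)\times SO(a,b-2)$ | $i(a+b-1-i)$ | $(1,\dots,1)$ |
| $SU(a,b)$ | $U(a,b-1)$ | $2i(a+b-i)$ | $(1,\dots,1)$ |

The entries need the following adjustments.

- In the first two rows, the central coordinate is $0$ if $n$ is odd. For $SL_n(\mathbb R)$ with $n$ even, the two central coordinates are $\pm\frac12$.
- For $Sp_{2n}(\mathbb R)$ and $SU(a,a)$, the last $Q_i$ is halved.
- For $SO(a,a+1)$, the last coordinate is $\frac12$. For $SO(a,a)$ it is $0$, and $Q_{a-1}=Q_a=a(a-1)/2$.

Apart from these adjustments, the $i$-th ratio in the definition of $p(S)$ is $Q_i/i$, which is largest at $i=1$. The adjustments change a ratio only in three cases. They give $n^2/(2n-2)$ for $SL_n(\mathbb R)$ with $n$ even, $2a^2/(2a-1)$ for $SO(a,a+1)$, and $a$ for $SO(a,a)$.

In the stated ranges these numbers are at most $Q_1$, and $Q_1=\min Q_i$. Hence $p_r=p(S)=Q_1$. ∎

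## 7. Proof of Theorem D

Put $\mathrm{wt}(S)=(\rho-\nu_S)(H_\alpha)$. Then $Z_p$ is the union of the orbits with $\mathrm{wt}(S)>x$.

We use the following consequence of (F2). If $Z_p$ contains every orbit of codimension $\ge c$, then $C_{Z_p}$ agrees with $C_{\mathcal B}$ in degrees $\ge c$. So it has no cohomology in degrees $>c$.

**(i)** Here $\mathcal B$ is the variety of self-dual complete flags $(F_l)$ in the symplectic space $\mathbb C^{2n+2}$, and $K_{\mathbb C}$ stabilizes a nondegenerate plane $\Pi$. The orbits are the sets $S_{ij}$ on which $\dim(\Pi\cap F_l)$ jumps at $l=i$ and $l=j$, where $i<j\le2n+2$ and $i+j\ge2n+3$ (see [MO]).

These are Schubert conditions on $\Pi$. So $\operatorname{codim}S_{ij}=4n+3-i-j$, and the closure order is the componentwise order on pairs $(i,j)$. We have $\nu_{S_{ij}}(H_\alpha)=e_i+e_j$, where
$$(e_1,\dots,e_{2n+2})=(-n-1,\dots,-1,1,\dots,n+1).$$
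Thus there are two kinds of orbits.

- If $i\ge n+2$, then $\mathrm{wt}=\operatorname{codim}$. The codimensions $0,\dots,2n-2$ occur.
- If $i\le n+1$, then $\mathrm{wt}=\operatorname{codim}+1$. The codimensions $n,\dots,2n$ occur.

The closure of an orbit of the second kind contains only orbits of that kind. It is also smooth. Indeed, the Schubert variety $\{\Pi\subset F_j,\ \Pi\cap F_i\ne0\}$ is smooth away from $\{\Pi\subset F_i\}$, and that locus is excluded because $F_i$ is isotropic.

Let $m=\lfloor x\rfloor$. Then $Z_p$ consists of all orbits of codimension $\geq m+1$, together with the orbits of the second kind of codimension $m$. So only the degrees $m$ and $m+1$ can occur. Degree $m$ occurs exactly when $n\le m\le2n$.

If $m+1\le2n-2$, an orbit of the first kind of codimension $m+1$ is dense in a component of $Z_p$. So degree $m+1$ occurs.

If $m\ge2n-2$, then $Z_p$ is the union of the smooth varieties
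$$Y_i=\bar S_{i,\,4n+3-m-i},\qquad 2n+1-m\le i\le n+1,$$
all of codimension $m$. The intersection of $Y_i$ with the union of its predecessors is either empty or equal to $\bar S_{i-1,\,4n+3-m-i}$, which is smooth of codimension $m+1$. By induction, the Mayer–Vietoris sequence
$$H^k_{Y}\oplus H^k_{Y'}\to H^k_{Y\cup Y'}\to H^{k+1}_{Y\cap Y'}$$
shows that only degree $m$ occurs. This proves (i).

**(ii)** In rank one, the non-closed orbits correspond to Kostant's minimal coset representatives $w$ for $P_\Delta$ with $w\delta(H_\alpha)>0$. The codimension is $\ell(w)$ and $\nu_S(H_\alpha)=w\delta(H_\alpha)$ (see [Col]). For $F_4$, the elements $w^{-1}H_\alpha$ are the positive long coroots, and $w\delta(H_\alpha)$ is their height. Including the three closed orbits, the pairs $(\operatorname{codim},\mathrm{wt})$ are
$$(0,0),\ (1,1),\ (2,2),\ (3,4),\ (4,5),\ (5,6),$$
$$(4,6),\ (5,7),\ (6,8),\ (6,9),\ (7,10)\ \text{twice},\ (8,11)\ \text{three times}.$$
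The second line lists the nine orbits in the smooth variety $Y_{\mathfrak q}$ of codimension $4$ with $L=Sp(2,1)\cdot U(1)$. They correspond to the orbits in (i) for $n=2$, with $(\operatorname{codim},\mathrm{wt})$ shifted by $(4,6)$.

For $x$ in $(0,1)$, $(1,2)$, $(2,4)$ and $(4,5)$, the set $Z_p$ is the union of all orbits of codimension at least $1$, $2$, $3$ and $4$, respectively. Exactly that degree occurs.

For $5<x<6$, the set $Z_p$ contains all orbits of codimension $\ge5$. Its components are $Y_{\mathfrak q}$ and the closure of the orbit $(5,6)$. So exactly the degrees $4$ and $5$ occur.

For $x>6$ we have $Z_p\subset Y_{\mathfrak q}$. In each fibre of $Y_{\mathfrak q}$ it is the set considered in (i) for $n=2$ and parameter $x-6$. By Kashiwara's equivalence, $\mathcal H^k_{Z_p}(\mathcal O_{\mathcal B})\ne0$ if and only if $\mathcal H^{k-4}_{Z_p}(\mathcal O_{Y_{\mathfrak q}})\neq0$. Part (i) now gives degree $5$ on $(6,7)$, degree $6$ on $(7,9)$, degree $7$ on $(9,10)$ and degree $8$ on $(10,11)$. ∎
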